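\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mct}{\mathcal{M}^{\mathrm{ct}}}
\newcommand{\Sbar}{\overline{\mathcal{S}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Vanishing on the boundary of $\overline{\mathcal{M}}_{g,n}$ and the uniqueness of $\lambda_g$}
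\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H10; Secondary 14C17, 14C30, 14H55}

\begin{document}

\begin{abstract}
We prove that, up to a scalar, $\lambda_g$ is the only rational cohomology class of degree at most $2g$ on $\Mbar_{g,n}$ that vanishes on the divisor of curves with a non-separating node. This holds for all stable $(g,n)$ with $g\geq1$, and the class is not assumed to be tautological. It follows that every Chern class of the Hodge bundle is characterised by its vanishing on one boundary stratum. Dually, the socle theorem of Faber--Pandharipande and Graber--Vakil for curves of compact type extends from tautological classes to all algebraic cycles modulo homological equivalence. We also show that the highest non-zero Chern class attached to the universal theta characteristic is an explicit multiple of $\lambda_g\lambda_{g-1}$ in the Chow ring.
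\end{abstract}

\maketitle
\tableofcontents

%-------------------------------------------%
\section{Introduction and results}
%-------------------------------------------%

Intersection numbers on the non-compact moduli spaces of curves are defined by means of two products of Chern classes $\lambda_i=c_i(\E)$ of the Hodge bundle. The class $\lambda_g$ vanishes on the complement of the locus $\Mct_{g,n}$ of curves of compact type, and $\lambda_g\lambda_{g-1}$ vanishes on the whole boundary of $\Mbar_g$ \cite{Fab99,FP00}. The question of whether these classes account for all such vanishing goes back to Hain and Looijenga \cite{HL97}, who conjectured that the tautological classes vanishing on the boundary form a free module of rank one (see also \cite{Fab11}). For compact type, the Gorenstein and exactness conjectures of Faber and Pandharipande \cite{FP00,FP05} together predict that $\lambda_g$ generates the corresponding ideal.

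The Gorenstein conjectures turned out to be false \cite{PT14,Pet16,CLS26,Pix26}, and $\lambda_g$ does not generate this ideal in all degrees (remark~\ref{rem:fail}). This leaves open the most basic part of the prediction: is $\lambda_g$ itself determined by its degree and its vanishing property?

\subsection*{The class $\lambda_g$}

We answer this question affirmatively. Throughout the paper we work over $\C$, and cohomology and Chow groups have rational coefficients. Let
\[
	\xi\colon\Mbar_{g-1,n+2}\longrightarrow\Mbar_{g,n}
\]
be the map that glues the last two marked points.

\begin{introthm}[Uniqueness of $\lambda_g$]\label{thm:A}
Let $g\geq1$ and $2g-2+n>0$. Then
\[
	\ker\Bigl(\xi^*\colon H^k(\Mbar_{g,n})\to H^k(\Mbar_{g-1,n+2})\Bigr)
	=
	\begin{cases}
		0\,, & k<2g\,,\\
		\Q\cdot\lambda_g\,, & k=2g\,.
	\end{cases}
\]
\end{introthm}

The injectivity of $\xi^*$ in low degrees goes back to Arbarello and Cornalba \cite{AC98}. Their method relies on the vanishing of the compactly supported cohomology of $\M_{g,n}$. With the vanishing theorems of \cite{Har86,CFP12,MSS13}, as collected in \cite{BFP24}, it covers the range $k<2g$. The new case is the degree $k=2g$ in which $\lambda_g$ lives. There the required vanishing is false, since $H^{2g}_c(\M_g)\neq0$ for $g=3,5$ and all $g\geq7$ by Chan, Galatius and Payne \cite{CGP21}. To our knowledge, the case $k=2g$ was not known in general even for tautological classes.

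Iterating the theorem characterises all the Chern classes of $\E$.

\begin{introcor}[Uniqueness of $\lambda_i$]\label{cor:B}
For $1\leq i\leq g$, a class of degree at most $2i$ on $\Mbar_{g,n}$ pulls back to zero under the iterated gluing map $\Mbar_{i-1,n+2(g-i+1)}\to\Mbar_{g,n}$ if and only if it is a scalar multiple of $\lambda_i$.
\end{introcor}

\subsection*{Curves of compact type}

Faber--Pandharipande \cite{FP05} and Graber--Vakil \cite{GV05} proved that the tautological ring of $\Mct_{g,n}$ is one-dimensional in codimension $2g-3+n$ and zero beyond. This does not imply theorem~\ref{thm:A}, because the tautological ring of $\Mbar_{g,n}$ lacks Poincar\'e duality. The statement dual to theorem~\ref{thm:A} concerns all cohomology classes that extend to $\Mbar_{g,n}$.

\begin{introthm}[The socle for compact type]\label{thm:C}
The image of $H^j(\Mbar_{g,n})\to H^j(\Mct_{g,n})$ is zero for $j>2(2g-3+n)$. For $j=2(2g-3+n)$, integration against $\lambda_g$ identifies it with $\Q$. In particular, the cohomology class of every $g$-dimensional subvariety $Z\subset\Mct_{g,n}$ is tautological, and it is determined by the number $\int_{\overline Z}\lambda_g$.
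\end{introthm}

The main case to understand is the open stratum $\M_g$. By hard Lefschetz, a class of degree $4g-6$ on $\Mbar_g$ is divisible by $\kappa_1^{g-3}$. We use tautological relations to represent $\kappa_1^{g-3}$ on $\M_g$ by a cycle on the locus of curves having a point $p$ with $h^0(3p)\geq2$. This locus can be parametrised explicitly, and it has no homology of the relevant degree and weight. Since the argument uses Hodge theory, it gives no information on the analogue of theorem~\ref{thm:A} in Chow.

\subsection*{The class $\lambda_g\lambda_{g-1}$}

We do not have a uniqueness theorem for $\lambda_g\lambda_{g-1}$. However, we can identify another natural class of the same degree with it. Let $\Sbar_g^{+}$ and $\Sbar_g^{-}$ be the even and odd components of the moduli space of spin curves, with universal curve $\pi$ and universal theta characteristic $\mc L$.

\begin{introthm}[Theta characteristics]\label{thm:D}
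Let $g\geq2$. In the Chow ring of $\Sbar_g^{\pm}$ we have $c_d(-R^\bullet\pi_*\mc L)=0$ for $d\geq2g$, and
\[
	c_{2g-1}(-R^\bullet\pi_*\mc L)=\bigl(-\tfrac12\bigr)^g\bigl(1\mp2^{1-g}\bigr)\,\lambda_g\lambda_{g-1}\,.
\]
\end{introthm}

The pushforwards of these Chern classes to $\Mbar_g$ are known as Chiodo classes. Bud, Politopoulos and Velstra \cite{BPV26} obtained a vanishing result for them and related their intersection numbers to Masur--Veech volumes. Theorem~\ref{thm:D} determines the top class itself and shows that it vanishes on the boundary in every genus (cf.\ \cite[conjecture~0.3]{BPV26}). Its proof is independent of theorem~\ref{thm:A} and rests on an idea of Gu\'er\'e \cite{Gue17}.

\subsection*{Outline of the paper}

\begin{itemize}
	\item In section~\ref{sec:rel}, we establish the relations among $\kappa$-classes that we need.
	\item In section~\ref{sec:W}, we represent $\kappa_1^{g-3}$ by a Weierstrass locus and study its homology.
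	\item In section~\ref{sec:proofs}, we prove theorems~\ref{thm:A} and~\ref{thm:C} and corollary~\ref{cor:B}.
	\item In section~\ref{sec:spin}, we prove theorem~\ref{thm:D}.
\end{itemize}

%-------------------------------------------%
\section{Tautological relations}\label{sec:rel}
%-------------------------------------------%

Let $R^d\subset H^{2d}(\M_g)$ be the span of the monomials of degree $d$ in the $\kappa$-classes, with $\kappa_0=2g-2$ and $\kappa_{-1}=0$. In this section, we prove the following auxiliary statement, which is predicted by Faber's conjectures \cite{Fab99}.

\begin{proposition}\label{prop:dim}
For $g\geq3$, we have $\dim R^{g-3}\leq1$.
\end{proposition}

Set $d=g-3$ and fix a linear form $\varphi\colon R^d\to\Q$, extended by zero to the other degrees. We encode $\varphi$ as an invariant of critical points of functions of one variable. Two classical families of relations then determine this invariant up to a scalar.

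\subsection{Linear forms and critical points}

Let $x(y)$ be a holomorphic function with a non-degenerate critical point $p$. Write $x-x(p)=w^2/2$ and $y=p+\sum_{k\geq1}y_kw^k$. The formal stationary phase expansion at $p$ is
\begin{equation}
	T(u)=\frac{1}{\sqrt{2\pi u}}\int e^{-(x(y)-x(p))/u}\,dy\coloneqq\sum_{k\geq0}(2k+1)!!\,y_{2k+1}u^k\,,
\end{equation}
and it is well defined up to sign.

\begin{definition}
With the above notation, set
\[
	\Phi(x,p)\coloneqq T(0)^{2-2g}\;\varphi\Bigl(\exp\Bigl(-\sum_{k\geq1}\kappa_k\,[u^k]\log T(u)\Bigr)\Bigr).
\]
The prefactor amounts to including the term $k=0$ in the exponential.
\end{definition}

The series $T$ depends only on $\delta=\frac12(y(w)-y(-w))$, which is half the difference of the two points of a fibre of $x$. Expand
\begin{equation}\label{eqn:ci}
	x-x(p)=\sum_{i\geq1}c_i\,q^i\,,\qquad q=\delta^2\,.
\end{equation}
Then $T(0)^{-2}=2c_1$, and $\Phi(x,p)=F(c_1,c_2,\dots)$ for some $F\in\Q[c_1^{\pm1},c_2,\dots,c_{d+1}]$. As the $c_i$ vary, the coefficients $[u^k]\log T$ for $1\leq k\leq d$ take arbitrary values. Hence $F$ determines $\varphi$.

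Replacing $x$ by $sx$ changes $T(u)$ into $s^{-1/2}T(u/s)$, while replacing $x(y)$ by $x(sy)$ changes it into $s^{-1}T(u)$. Therefore every monomial $\prod_ic_i^{k_i}$ of $F$ satisfies
\begin{equation}\label{eqn:hom}
	\sum_ik_i=g-1-d=2\,,\qquad\quad\sum_ii\,k_i=g-1\,.
\end{equation}

\subsection{Cancellation of poles}

We first recall the Faber--Zagier relations, proved in \cite{PP21}. Consider
\[
	A(z)=\sum_{k\geq0}\frac{(6k)!}{(3k)!(2k)!}z^k\,,\qquad
	B(z)=\sum_{k\geq0}\frac{(6k)!}{(3k)!(2k)!}\frac{6k+1}{6k-1}z^k\,,
\]
and set $\Psi=(1+zp_3+z^2p_6+\cdots)A(z)+(p_1+zp_4+z^2p_7+\cdots)B(z)$. For a partition $\sigma$ with no part congruent to $2$ modulo $3$, let $\mathrm{FZ}_\sigma\in R^d$ be the coefficient of $p^\sigma$ in the degree $d$ part of $\exp(-\sum_{k\geq0}\kappa_k[z^k]\log\Psi)$. The relations state that
\begin{equation}\label{eqn:FZ}
	\mathrm{FZ}_\sigma=0\qquad\text{if }\;g-1-3d+|\sigma|\;\text{ is even and negative.}
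\end{equation}
The next lemma reads them as a cancellation of poles, following the point of view of \cite{PPZ15,Jan18}.

\begin{lemma}\label{lem:reg}
Consider the space of polynomials $x(y)$ of a fixed degree. The sum $\sum_p\Phi(x,p)$ over all critical points, defined where these are non-degenerate, extends holomorphically to the whole space.
\end{lemma}

\begin{proof}
The polynomials for which $x'$, $x''$ and $x'''$ have a common zero form a subset of codimension at least two. By Hartogs' theorem, it suffices to consider two critical points that collide at a point where $x'''\neq0$. Near such a point there is a coordinate $Y$, depending holomorphically on $x$, such that
\[
	x=\frac{Y^3}{3}-\epsilon^2\,Y+\mathrm{const}\,,\qquad dy=\rho(Y)\,dY\,.
\]
Here $\epsilon^2$ is a holomorphic function of $x$ that vanishes at the collision.

Write $\rho=\alpha_0+\beta_0Y+(Y^2-\epsilon^2)\rho_1$. Under the integral, integration by parts replaces the last term by $u\rho_1'$. By iterating, we replace $\rho$ by $\alpha(u)+\beta(u)Y$, where the coefficients $\alpha_j,\beta_j$ of these power series are holomorphic in $x$, and $\alpha_0\neq0$ at the collision.

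At the critical point $Y=\epsilon$, set $z=u/(576\epsilon^3)$. Expanding the cubic term shows that the form $dY$ contributes $(2\epsilon)^{-1/2}A(z)$. Differentiating with respect to $\epsilon^2$ shows that $YdY$ contributes $-\epsilon(2\epsilon)^{-1/2}B(z)$. Thus $T=(2\epsilon)^{-1/2}\alpha_0\Psi$, with
\[
	p_{3j}=576^j\,\frac{\alpha_j}{\alpha_0}\,\epsilon^{3j}\,,\qquad\quad
	p_{3j+1}=-576^j\,\frac{\beta_j}{\alpha_0}\,\epsilon^{3j+1}\,.
\]
The contribution of this critical point is therefore of the form
\[
	\sum_\sigma h_\sigma(x)\,\varphi(\mathrm{FZ}_\sigma)\,\epsilon^{g-1-3d+|\sigma|}\,,
\]
with $h_\sigma$ holomorphic. The series converges for small $\epsilon\neq0$, as it is the expansion of a rational function of finitely many $p_j$ whose denominator is a power of $1-p_1$. The other critical point is obtained by changing the sign of $\epsilon$. In the sum of the two contributions the odd powers of $\epsilon$ cancel, and the negative even powers vanish by \eqref{eqn:FZ}.
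\end{proof}

We now let three critical points collide symmetrically. This is the degeneration behind the $4$-spin relations, which were used in \cite{PPZ19} to bound the dimension of $R^d$.

\begin{lemma}\label{lem:poly}
No negative power of $c_1$ occurs in $F$. Consequently,
\begin{equation}\label{eqn:quad}
	F=\sum_{\substack{i+j=g-1\\ i,j\geq1}}f_{i,j}\,c_ic_j\,,\qquad f_{i,j}=f_{j,i}\in\Q\,.
\end{equation}
\end{lemma}

\begin{proof}
Take $x(y)=X(y^2)$, where $X(Y)=\sum_{i=1}^mc_iY^i$ and $m\geq\max(2,d+1)$. Then $\Phi(x,0)=F(c)$. For $c_2\neq0$ and $c_1$ small, $X$ has a critical point $Y_0=-c_1/(2c_2)+O(c_1^2)$. The critical points $\pm\sqrt{Y_0}$ of $x$ have the same coefficients \eqref{eqn:ci}, which we denote by $c_i'$. At a general point of the hyperplane $c_1=0$, all the remaining critical points of $x$ are non-degenerate. By lemma~\ref{lem:reg},
\begin{equation}\label{eqn:three}
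	F(c)+2F(c')\quad\text{has no pole along }c_1=0\,.
\end{equation}

Let us compute $c'$. Let $Y_\pm$ be the two solutions of $X(Y)-X(Y_0)=\tau$ near $Y_0$, and set
\[
	G(\tau)=\tfrac12(Y_++Y_-)\,,\qquad\quad H(\tau)=\tfrac14(Y_+-Y_-)^2\,.
\]
These are holomorphic in $(\tau,c)$, also across $c_1=0$, and they satisfy $G(0)=Y_0$, $H(0)=0$ and $H'(0)=2/X''(Y_0)$. The quantity $q=\frac14(\sqrt{Y_+}-\sqrt{Y_-})^2$ satisfies
\[
	H(\tau)=4q\,\bigl(G(\tau)-q\bigr)\,.
\]
Solving for $\tau=\sum_ic_i'q^i$, we see that the $c_i'$ are holomorphic across $c_1=0$, and that $c_1'=-2c_1+O(c_1^2)$.

Next take $X=Y^2+\eta Y^i$ with $i\geq3$, and work modulo $\eta^2$. Then $Y_\pm=\pm\sqrt\tau-\frac\eta2(\pm\sqrt\tau)^{i-1}$, so that
\[
	(G,H)=
	\begin{cases}
		\bigl(-\tfrac\eta2\tau^{(i-1)/2},\ \tau\bigr)\,, & i\text{ odd},\\
		\bigl(0,\ \tau-\eta\,\tau^{i/2}\bigr)\,, & i\text{ even}.
	\end{cases}
\]
In both cases $\tau=-4q^2\pm2^i\eta\,q^i$. Thus, on the locus $c_1=0$, $c_2=1$, and with $\mathfrak m=(c_3,\dots,c_m)$, we have
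\[
	c_2'\equiv-4\pmod{\mathfrak m}\,,\qquad\quad c_i'\equiv\pm2^ic_i\pmod{\mathfrak m^2}\quad\text{for }3\leq i\leq m\,.
\]

Suppose that $F$ has a pole of order $e>0$ at $c_1=0$, with leading coefficient $Q(c_2,\dots,c_m)$. By \eqref{eqn:three}, the function $Q(c)+2(-2)^{-e}Q(c')$ vanishes on $c_1=0$. Set $c_2=1$, which loses nothing since $Q$ is homogeneous, and choose a monomial of $Q$ of lowest degree in $c_3,\dots,c_m$. By \eqref{eqn:hom}, its coefficient in this function is $1\pm2^g$ times its coefficient in $Q$. This is non-zero, a contradiction. Equation~\eqref{eqn:quad} now follows from \eqref{eqn:hom}.
\end{proof}

\subsection{The theta relation}

Let $\pi\colon\mc C_g^4\to\M_g$ be the fourth fibre power of the universal curve, with relative canonical classes $K_i$ and diagonals $\Delta_{ij}$. Set
\[
	\theta(a)=\frac12\sum_ia_i^2K_i-\sum_{i<j}a_ia_j\Delta_{ij}\,.
\]
For integers $a_i$ of sum zero, this is the pullback of the theta class of the universal Jacobian, and $\theta(a)^{g+1}=0$ \cite{RW12,Hai13,GZ14}. By polynomiality, the vanishing holds on the whole hyperplane $\sum_ia_i=0$.

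Define a linear form $\ell$ on power series in $q_1,q_2$ by
\[
	\ell(q_1^iq_2^j)=(2i+1)(2j+1)f_{i,j}\qquad\text{if }i,j\geq1\text{ and }i+j=g-1\,,
\]
and by zero on all other monomials. It is symmetric in $q_1$ and $q_2$. For $k=1,2$, we write $q_k=\delta_k^2$ and $s_k(a)=\sinh(a\delta_k)/\delta_k$.

\begin{lemma}\label{lem:quartic}
If $a_1+a_2+a_3+a_4=0$, then $\ell\bigl(\prod_{i=1}^4(s_1(a_i)-s_2(a_i))\bigr)=0$.
\end{lemma}

\begin{proof}
Consider $x(y)=y^2/2-\sum_{i=1}^4t_ie^{a_iy}$ and its critical point $p$ near the origin. We work modulo the $t_i^2$, and compute the coefficient of $t_1t_2t_3t_4$ in $\Phi(x,p)$ in two ways. For $I\subset\{1,2,3,4\}$, write $t_I=\prod_{i\in I}t_i$ and $a_I=\sum_{i\in I}a_i$.

First, Gaussian integration gives
\[
	e^{-x(p)/u}\,T(u)=\sum_It_I\,u^{-|I|}e^{ua_I^2/2}=\sum_It_I\sum_\Gamma w(\Gamma)\,u^{E(\Gamma)-V(\Gamma)}\,.
\]
Here $\Gamma$ runs over the multigraphs with vertex set $I$, and $E$ and $V$ count edges and vertices. If $m_{ij}$ edges join $i$ to $j$, the weight is $w(\Gamma)=\prod_i\frac{(a_i^2/2)^{m_{ii}}}{m_{ii}!}\prod_{i<j}\frac{(a_ia_j)^{m_{ij}}}{m_{ij}!}$. The logarithm of this series is the same sum over connected graphs. The trees give $-x(p)/u$, and the other connected graphs give $\log T$. Hence
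\[
	[t_1t_2t_3t_4]\,\Phi(x,p)=\varphi\Bigl(\sum_\Gamma w(\Gamma)\prod_{\Gamma'}\bigl(-\kappa_{E(\Gamma')-V(\Gamma')}\bigr)\Bigr),
\]
where $\Gamma$ has four vertices and $\Gamma'$ runs over its components.

The class $e^{\theta(a)}$ is a sum over the same graphs with the same weights, where a loop carries $K_i$ and any other edge carries $-\Delta_{ij}$. Since $-\Delta_{ij}$ restricts to $K_i$ on the diagonal, a component with $V$ vertices and $E$ edges pushes forward to $(-1)^{V-1}\kappa_{E-V}$. As $d+4=g+1$, we find
\begin{equation}\label{eqn:first}
	[t_1t_2t_3t_4]\,\Phi(x,p)=\frac{\varphi\bigl(\pi_*\theta(a)^{g+1}\bigr)}{(g+1)!}=0\,.
\end{equation}

For the second computation, set $s(a)=\sinh(a\delta)/\delta$. Let $N(q)$ be the critical value with respect to $v$ of
\[
	\frac1{2\delta}\int_{v-\delta}^{v+\delta}x(y)\,dy=\frac{v^2}2+\frac q6-\sum_it_i\frac{s(a_i)}{a_i}e^{a_iv}\,.
\]
At the critical point we have $x(v+\delta)=x(v-\delta)$, and this common value equals $\frac{d}{d\delta}(\delta N)$. Thus $N(q)=x(p)+\sum_i\frac{c_i}{2i+1}q^i$, and \eqref{eqn:quad} becomes $\Phi(x,p)=\ell\bigl(N(q_1)N(q_2)\bigr)$. As above, the critical value is a sum over trees, which Cayley's formula evaluates as
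\[
	N(q)=\frac q6-\sum_{I\neq\emptyset}t_I\,a_I^{|I|-2}\prod_{i\in I}s(a_i)\,.
\]
When $\sum_ia_i=0$, the term with $|I|=4$ vanishes. For complementary non-empty sets $I$ and $J$ we have $a_I^{|I|-2}a_J^{|J|-2}=(-1)^{|J|}$. Therefore
\[
	[t_1t_2t_3t_4]\,N(q_1)N(q_2)=\prod_i\bigl(s_1(a_i)-s_2(a_i)\bigr)-\prod_is_1(a_i)-\prod_is_2(a_i)\,.
\]
Each of the last two products involves only one of the $q_k$, so it is killed by $\ell$. We conclude by \eqref{eqn:first}.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:dim}]
With $\partial_i=\partial/\partial a_i$, consider the operator
\[
	\mc D=(\partial_1-\partial_2+\partial_3-\partial_4)(\partial_1-\partial_2-\partial_3+\partial_4)\prod_{i<j}(\partial_i-\partial_j)\,.
\]
Each factor is tangent to the hyperplane $\sum_ia_i=0$, so we may apply $\mc D$ to the identity of lemma~\ref{lem:quartic}.

The product in that lemma is a combination of exponentials $e^{\mu\cdot a}$ with $\mu_i\in\{\pm\delta_1,\pm\delta_2\}$. The Vandermonde factor of $\mc D$ kills those in which two of the $\mu_i$ agree. Among the others, the first two factors kill all except those with $\mu_2=-\mu_1$ and $\mu_4=-\mu_3$. Each of the eight surviving exponentials has coefficient $1/(16q_1q_2)$, and $\mc D$ multiplies it by $16\mu_1\mu_3(\mu_1^2-\mu_3^2)^3$. Setting $b=a_1-a_2$ and $b'=a_3-a_4$, we get
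\[
	\mc D\prod_i\bigl(s_1(a_i)-s_2(a_i)\bigr)=4(q_1-q_2)^3\bigl(s_1(b)s_2(b')-s_2(b)s_1(b')\bigr)\,.
\]
As $\ell$ is symmetric, the two terms contribute equally. The variables $b$ and $b'$ are independent on the hyperplane, so expanding in them gives
\[
	\ell\bigl((q_1-q_2)^3q_1^iq_2^j\bigr)=0\qquad\text{for all }i,j\geq0\,.
\]
In other words, the sequence $\ell(q_1^iq_2^{g-1-i})$, for $0\leq i\leq g-1$, has vanishing third differences. It also vanishes at both ends, hence it is proportional to $i(g-1-i)$. This determines $F$, and thus $\varphi$, up to a scalar.
\end{proof}

\begin{example}
For $g=5$ and $c_1=\frac12$, the definition gives $F=15\varphi(\kappa_2)c_3+\varphi(\frac92\kappa_1^2-48\kappa_2)c_2^2$. The proof gives $f_{1,3}:f_{2,2}=\frac17:\frac4{25}$. We recover the relation $\kappa_1^2=\frac{72}5\kappa_2$ on $\M_5$ from \cite{Fab99}.
\end{example}

%-------------------------------------------%
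\section{A Weierstrass locus}\label{sec:W}
%-------------------------------------------%

In this section, we assume $g\geq3$ and study the locus
\[
	\mc W=\{(C,p)\mid h^0(C,\mc O(3p))\geq2\}\subset\M_{g,1}\,.
\]
Such a point $p$ is a Weierstrass point, so the forgetful map $\pi\colon\mc W\to\M_g$ is finite.

\subsection{Pure homology}

For a separated Deligne--Mumford stack $X$ of finite type, let $P_k(X)=W_{-k}H^{\mathrm{BM}}_k(X)$ be the lowest weight part of its Borel--Moore homology. For $X$ smooth, let $P^k(X)=W_kH^k(X)$, which is the image of the cohomology of any smooth compactification. We use the following consequences of mixed Hodge theory \cite{Del74}, in the manner of \cite{AC98,CLP24}.
\begin{enumerate}
	\item[(P1)] If $Z\subset X$ is closed, then $P_k(Z)\to P_k(X)\to P_k(X\smallsetminus Z)\to0$ is exact. A proper surjective map induces a surjection on $P_k$.
	\item[(P2)] The groups $P_k$ satisfy the K\"unneth formula. If $X$ is smooth of dimension $m$, then $P_k(X)\cong P^{2m-k}(X)$.
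	\item[(P3)] If $f\colon Y\to X$ is a map with $X$ smooth, $\gamma\in P^k(X)$, and $\zeta$ is an algebraic $m$-cycle on $Y$, then $f^*\gamma\cap\zeta\in P_{2m-k}(Y)$.
\end{enumerate}

\subsection{The semigroup strata}

We stratify $\mc W$ by the Weierstrass semigroup $S$ of the marked point, and we give each stratum $\M^S$ its reduced structure. Either $S=\langle2,2g+1\rangle$, or $S=\langle3,a,b\rangle$, where $a<b$ are the least elements of $S$ in the two non-zero residue classes modulo $3$. In the second case, counting gaps gives $a+b=3g+3$. Moreover $b\leq2a$, and hence $b-a\leq g+1$.

The parametrisation below is an explicit case of Pinkham's construction \cite{Pin74}, written with the classical multiplication table of a triple cover \cite{Mir85}.

\begin{lemma}\label{lem:strata}
Every non-empty stratum $\M^S\subset\mc W$ is smooth and irreducible, with $g+2\leq\dim\M^S\leq2g$, and $P^k(\M^S)=0$ for $k>2$. Consequently, $P_k(\mc W)=0$ for $k\leq2g+1$.
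\end{lemma}

\begin{proof}
Let $\widetilde\M^S\to\M^S$ be the $\C^\times$-bundle of non-zero tangent vectors at $p$. Given such a vector, call a regular function on $C\smallsetminus\{p\}$ monic if its leading Laurent coefficient at $p$ equals $1$.

Suppose that $S=\langle3,a,b\rangle$. Choose monic functions $x,y_1,y_2$ with poles of orders $3,a,b$. Then $1,y_1,y_2$ is a basis of the ring of $C\smallsetminus\{p\}$ over $\C[x]$. There is a unique way to add polynomials in $x$, of smaller pole order, to $y_1$ and $y_2$ so that $y_1y_2\in\C[x]$. After this normalisation, associativity forces
\begin{equation}\label{eqn:table}
	y_1y_2=f_1f_4\,,\qquad
	y_1^2=f_1y_2+f_2y_1-f_1f_3\,,\qquad
	y_2^2=f_4y_1+f_3y_2-f_2f_4\,,
\end{equation}
with $f_i\in\C[x]$. Comparing pole orders, $f_1$ and $f_4$ are monic of degrees $(2a-b)/3$ and $(2b-a)/3$, while $3\deg f_2<a$ and $3\deg f_3<b$. Such quadruples form an affine space of dimension $(g+1)+(g+2)=2g+3$.

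Conversely, for any such quadruple, \eqref{eqn:table} defines a filtered algebra whose associated graded ring is the semigroup ring $\C[S]$. The $\mathrm{Proj}$ of its Rees algebra is an integral curve of arithmetic genus $g$. It has a single point at infinity, which is smooth, has semigroup $S$ and carries a tangent vector. Let $U$ be the open set of quadruples for which the curve is smooth.

On $\widetilde\M^S$, the spaces $H^0(C,\mc O(kp))$ have constant dimension and form vector bundles, so both constructions work in families. They identify $U$ with the space of normalised triples $(x,y_1,y_2)$ over $\widetilde\M^S$. The freedom in such a triple consists in adding a constant to $x$, and in adding $h(x)y_1$ to $y_2$, with $3\deg h<b-a$, before normalising. Hence $U\to\widetilde\M^S$ is a locally trivial fibration in affine spaces of dimension $\lfloor\frac{b-a}3\rfloor+2$. It follows that $\M^S$ is smooth and irreducible, with
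\[
	2g\geq\dim\M^S=2g-\Bigl\lfloor\frac{b-a}3\Bigr\rfloor\geq2g-\Bigl\lfloor\frac{g+1}3\Bigr\rfloor\geq g+2\,.
\]
For $S=\langle2,2g+1\rangle$, the same argument with the equation $y^2=f(x)$, where $f$ is monic of degree $2g+1$, gives a smooth irreducible stratum of dimension $2g-1\geq g+2$.

In both cases $U$ is open in an affine space, so $P^k(\widetilde\M^S)=P^k(U)=0$ for $k>0$. The Gysin sequence then gives $P^k(\M^S)=\psi\cdot P^{k-2}(\M^S)$ for $k>0$. On $\M^S$, the filtration of $\E$ by order of vanishing at $p$ shows that its Chern roots are the classes $l\psi$, where $l$ runs over the gaps of $S$. Since $\ch_2(\E)=0$ \cite{Mum83}, we get $\psi^2=0$, and thus $P^k(\M^S)=0$ for $k>2$.

By (P2), we have $P_k(\M^S)=0$ for $k<2\dim\M^S-2$, in particular for $k\leq2g+1$. The last claim follows from (P1).
\end{proof}

\subsection{The class of the locus}

Let $\mc H_g\subset\M_g$ be the hyperelliptic locus. Looijenga \cite{Loo95} proved that every class in $R^{g-2}$ is a multiple of $[\mc H_g]$, and Faber \cite{Fab99} proved that $\int_{\Mbar_g}\kappa_{g-2}\lambda_g\lambda_{g-1}\neq0$.

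\begin{proposition}\label{prop:kill}
The class $\kappa_1^{g-3}\in H^{2g-6}(\M_g)$ is the pushforward of a $2g$-dimensional cycle on $\mc W$. It annihilates $P^k(\M_g)$ for all $k\geq2g-1$.
\end{proposition}

\begin{proof}
By Riemann--Roch, $\mc W$ is the locus where the evaluation map $H^0(\omega_C)\to H^0(\omega_C|_{3p})$ is not surjective. Its expected dimension is $2g$, so by lemma~\ref{lem:strata} it has pure dimension $2g$. The Porteous formula provides an effective cycle $\zeta$ with support $\mc W$, whose class is a polynomial in $\psi$ and the $\lambda_i$. As the $\lambda_i$ are polynomials in the $\kappa$-classes on $\M_g$ \cite{Mum83}, we have $\pi_*\zeta\in R^{g-3}$.

We claim that $\pi_*\zeta\neq0$. Since $\lambda_g\lambda_{g-1}$ vanishes on the boundary, integration against it defines a linear form $I$ on $P^{2g-4}(\M_g)$. The Hodge bundle is nef \cite{Fuj78}, so $I$ is non-negative on effective cycles \cite{FL83}. By the results of Looijenga and Faber, $I([\mc H_g])$ is non-zero, and thus positive.

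Now $\mc H_g$ has codimension one in $\pi(\mc W)$, and $\kappa_1$ is ample on $\Mbar_g$ \cite{CH88}. Hence some positive multiple of $\kappa_1$ is represented by a divisor that contains $\mc H_g$ but no component of $\pi(\mc W)$. Its intersection with $\pi_*\zeta$ is an effective cycle having $\mc H_g$ as a component. Therefore $I(\kappa_1\cdot\pi_*\zeta)>0$, which proves the claim.

By proposition~\ref{prop:dim}, the class $\kappa_1^{g-3}$ is a multiple of $\pi_*\zeta$. For $\gamma\in P^k(\M_g)$, the product $\gamma\cdot\pi_*\zeta$ is the pushforward of $\pi^*\gamma\cap\zeta$, which lies in $P_{4g-k}(\mc W)$ by (P3). For $k\geq2g-1$, this group vanishes by lemma~\ref{lem:strata}.
\end{proof}

%-------------------------------------------%
\section{Hard Lefschetz and uniqueness}\label{sec:proofs}
%-------------------------------------------%

In this section, we first treat the open strata of $\Mct_{g,n}$, and then assemble them.

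\subsection{Smooth curves}

Let $g\geq2$, and let $\V$ be the local system on $\M_g$ with fibre $H^1(C)$. It has weight one, and we write $P^k(\M_g,\V)=W_{k+1}H^k(\M_g,\V)$.

\begin{lemma}\label{lem:HL}
For $\mathbb L=\Q$ or $\V$ and for $e\geq0$, we have $P^{3g-3+e}(\M_g,\mathbb L)=\kappa_1^e\cdot P^{3g-3-e}(\M_g,\mathbb L)$.
\end{lemma}

\begin{proof}
Let $U$ be the smooth variety of curves with level $3$ structure, and let $Y$ be the normalisation in $U$ of the coarse space of $\Mbar_g$. The class $\kappa_1$ is ample on $Y$. By hard Lefschetz for intersection cohomology \cite{BBD82,Sai88}, multiplication by $\kappa_1^e$ maps $IH^{3g-3-e}(Y,\mathbb L)$ onto $IH^{3g-3+e}(Y,\mathbb L)$. The image of $IH^k(Y,\mathbb L)$ in $H^k(U,\mathbb L)$ is the lowest weight part \cite{PS12}. This proves the statement on $U$, and we conclude by taking invariants under the covering group.
\end{proof}

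\begin{proposition}\label{prop:open}
If $(g,n)\neq(0,3),(1,1)$, then $P_k(\M_{g,n})=0$ for $k\leq2g$.
\end{proposition}

\begin{proof}
By (P2), we have to show that $P^j(\M_{g,n})=0$ for $j\geq4g-6+2n$.

For $g\leq1$ the coarse moduli space is affine, and $j$ exceeds its dimension unless $(g,n,j)=(1,2,2)$. In that case, $H^2$ of the universal elliptic curve is spanned by the class of the zero section, which restricts to zero on $\M_{1,2}$.

Let $g\geq2$. We claim that
\begin{equation}\label{eqn:base}
	P^j(\M_g)=0\quad\text{for }j\geq4g-6\,,\qquad\quad
	P^j(\M_g,\V)=0\quad\text{for }j\geq4g-5\,.
\end{equation}
The first claim holds for $g=2$, since $\M_2$ has the rational cohomology of a point. For $g\geq3$ and $i\geq0$, lemma~\ref{lem:HL} and proposition~\ref{prop:kill} give
\[
	P^{4g-6+i}(\M_g)=\kappa_1^{g-3+i}\cdot P^{2g-i}(\M_g)\subset\kappa_1^{g-3}\cdot P^{2g+i}(\M_g)=0\,.
\]
For the second claim, lemma~\ref{lem:HL} shows that the classes in question are divisible by $\kappa_1^{g-2}$, which is a multiple of $[\mc H_g]$. Multiplication by $[\mc H_g]$ factors through $H^\bullet(\mc H_g,\V)$. This group vanishes, because the hyperelliptic involution acts on $\V$ by $-1$.

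Finally, let $n\geq1$. The space $\M_{g,n}$ is open in the fibre power $\pi\colon\mc C_g^n\to\M_g$, so it suffices to show that $P^j(\mc C_g^n)=0$. The Leray spectral sequence of $\pi$ is compatible with mixed Hodge structures \cite{Ara05}. We thus need the weight $j$ part of each $H^{j-i}(\M_g,R^i\pi_*\Q)$ to vanish. For $i\leq2n-2$ the whole group is zero, since $\M_g$ has virtual cohomological dimension $4g-5$ \cite{Har86}. For $i=2n-1$ and $i=2n$, the local system is a Tate twist of $\V^{\oplus n}$ and of $\Q$ respectively, and \eqref{eqn:base} applies.
\end{proof}

\subsection{Curves of compact type}

\begin{proof}[Proof of theorem~\ref{thm:C}]
By (P2), the statement concerns the groups $P_k(\Mct_{g,n})$ for $k\leq2g$. The space $\Mct_{g,n}$ is stratified by stable trees, and each stratum is a finite quotient of a product $\prod_v\M_{g_v,n_v}$ with $\sum_vg_v=g$.

The spaces $\M_{0,3}$ and $\M_{1,1}$ are rationally acyclic. Their Borel--Moore homology is spanned by the fundamental class, which has degree $2g_v$. For every other vertex, $P_k(\M_{g_v,n_v})$ vanishes for $k\leq2g_v$ by proposition~\ref{prop:open}. By (P1) and (P2), we conclude that $P_k(\Mct_{g,n})=0$ for $k<2g$, and that $P_{2g}(\Mct_{g,n})$ is spanned by the classes of the strata whose vertices all have type $(0,3)$ or $(1,1)$.

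If $g+n=2$, there is only one such stratum. Otherwise, each of them is the image of $\{\mathrm{pt}\}\times(\M_{1,1})^g$ under the proper map
\[
	\Mbar_{0,g+n}\times(\M_{1,1})^g\longrightarrow\Mct_{g,n}
\]
that attaches $g$ elliptic tails. Since $\Mbar_{0,g+n}$ is connected, their classes are proportional. Integration against $\lambda_g$ is well defined on $P_{2g}(\Mct_{g,n})$ because $\xi^*\lambda_g=0$. It is non-zero, as $\lambda_g$ has degree $24^{-g}$ on $\{\mathrm{pt}\}\times(\Mbar_{1,1})^g$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:A}]
The image of $\xi$ is the complement of $\Mct_{g,n}$. By (P1), the sequence
\[
	H_k(\Mbar_{g-1,n+2})\xrightarrow{\ \xi_*\ }H_k(\Mbar_{g,n})\longrightarrow P_k(\Mct_{g,n})\longrightarrow0
\]
is exact. Hence the kernel of $\xi^*$ in degree $k$ is dual to $P_k(\Mct_{g,n})$. By theorem~\ref{thm:C}, it is zero for $k<2g$ and spanned by $\lambda_g$ for $k=2g$.
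\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:B}]
By theorem~\ref{thm:A}, the pullback from genus $h$ to genus $h-1$ is injective in degrees at most $2i$ whenever $h>i$. It sends $\lambda_i$ to $\lambda_i$, since the two Hodge bundles differ by a trivial line bundle. In the same degrees, the kernel of the last pullback, from genus $i$ to genus $i-1$, is spanned by $\lambda_i$.
\end{proof}

\begin{remark}\label{rem:fail}
Some restriction on the degree is necessary, even for tautological classes. Petersen \cite{Pet16} showed that the even cohomology of $\Mbar_{2,8}$ is tautological, and that the $\lambda_2$-pairing on the tautological cohomology of $\Mct_{2,8}$ is degenerate. By the duality used above, some tautological class in the kernel of $\xi^*$ is therefore not divisible by $\lambda_2$. We do not determine the first degree in which this happens for general $(g,n)$.
\end{remark}

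%-------------------------------------------%
\section{Theta characteristics}\label{sec:spin}
%-------------------------------------------%

In this section, $\Sbar$ denotes one of the two components $\Sbar_g^{\pm}$ of the moduli space of twisted stable curves $C$ with a line bundle $L$ and an isomorphism $L^{\otimes2}\cong\omega_C$, as in \cite{Chi08}. We work in its Chow ring. Set $\Lambda(t)=\sum_i\lambda_it^i$, and define classes $z_j$ of codimension $j$ by
\begin{equation}\label{eqn:z}
	\sum_{j\geq0}z_j\coloneqq\Lambda(\tfrac12)\cdot c(-R^\bullet\pi_*\mc L)\,.
\end{equation}
The next lemma is a version of Gu\'er\'e's formula \cite{Gue17} for the product of $\lambda_g$ with Witten's class. We include a proof in the form that we need.

\begin{lemma}\label{lem:z}
We have $z_j=0$ for $j>g$, and $z_g=\pm2^{-g}\lambda_g$ on $\Sbar_g^\pm$.
\end{lemma}

\begin{proof}
Represent $R^\bullet\pi_*\mc L$ by a map $\mc A\to\mc B$ of vector bundles, which have the same rank. Its kernel $\mc Z\subset\mathrm{Tot}(\mc A)$ parametrises triples $(C,L,\sigma)$ with $\sigma\in H^0(L)$. The localised top Chern class of $\mc B$ is a class $[\mc Z]^{\mathrm{vir}}$ of dimension $3g-3$.

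The map $\sigma\mapsto\sigma^2$ from $\mc Z$ to $\mathrm{Tot}(\E)$ is equivariant for the scaling actions of weights $1$ and $2$. It is finite, because the preimage of the zero section is supported on the zero section. Identify the equivariant Chow ring of $\mathrm{Tot}(\E)$ with the polynomials in the equivariant parameter $t$ over the Chow ring of $\Sbar$. By localisation, the pushforward of $[\mc Z]^{\mathrm{vir}}$ is the ratio of equivariant Euler classes
\[
	\frac{e(\E)\,e(\mc B)}{e(\mc A)}=2^g\sum_{j\geq0}z_j\,t^{g-j}\,.
\]
As this is a polynomial in $t$, we get $z_j=0$ for $j>g$. Moreover, $2^gz_g$ is the non-equivariant pushforward.

By Serre duality, $\sigma$ defines a cosection of the obstruction sheaf, which is surjective where $\sigma\neq0$. Chang, Li and Li \cite{CLL15} deduce that $[\mc Z]^{\mathrm{vir}}$ is the pushforward of a cycle on the zero section. For dimension reasons this cycle is a multiple of $[\Sbar]$, so $z_g$ is a multiple of $\lambda_g$.

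To find the constant, restrict to curves with $g$ elliptic tails attached to a fixed rational curve (for $g=2$, to each other). There $\lambda_g\neq0$. At a separating node the stabiliser acts non-trivially on $L$, so $R^\bullet\pi_*\mc L$ is the direct sum of the contributions of the components, and the rational component contributes zero. An even tail also contributes zero. An odd tail contributes $\mc N-\mc N^{-1}$, where $\mc N^{\otimes2}$ is its Hodge bundle. Thus \eqref{eqn:z} restricts to the product of a factor $1+\frac12\lambda_1$ for each even tail and a factor $1-\frac12\lambda_1$ for each odd tail. The parity of $L$ is that of the number of odd tails, which gives the result.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:D}]
Over $\Mct_g$ all nodes are separating. There, for $m\geq1$, Chiodo's formula \cite{Chi08} for $\ch_m(R^\bullet\pi_*\mc L)$ is obtained from Mumford's formula \cite{Mum83} for $\ch_m(\E)$ by replacing the Bernoulli number $B_{m+1}$ with $B_{m+1}(\frac12)=(2^{-m}-1)B_{m+1}$. Hence
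\[
	2^{-m}\ch_m(\E)-\ch_m(R^\bullet\pi_*\mc L)=\ch_m(\E)\qquad\text{over }\Mct_g\,,
\]
that is, $z_j=\lambda_j$ over $\Mct_g$. By excision, $z_j-\lambda_j$ is supported over the image of $\xi$, where $\lambda_g$ vanishes. Thus $\lambda_gz_j=\lambda_g\lambda_j$ on $\Sbar$.

Mumford's relation $\Lambda(t)\Lambda(-t)=1$ and lemma~\ref{lem:z} give
\[
	c(-R^\bullet\pi_*\mc L)=\Lambda(-\tfrac12)\,(1+z_1+\dots+z_g)\,.
\]
There are no terms of codimension greater than $2g$, and the term of codimension $2g$ is a multiple of $\lambda_g^2=0$. In codimension $2g-1$ we find
\[
	\bigl(-\tfrac12\bigr)^g\lambda_gz_{g-1}+\bigl(-\tfrac12\bigr)^{g-1}\lambda_{g-1}z_g
	=\bigl(-\tfrac12\bigr)^g\bigl(1\mp2^{1-g}\bigr)\lambda_g\lambda_{g-1}\,.\qedhere
\]
\end{proof}

\end{document}
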